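\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bN}{\boldsymbol\nabla}
\newcommand{\bD}{\boldsymbol\Delta}
\newcommand{\vh}{\widehat v}
\newcommand{\tom}{\widetilde\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\ctr}{ctr}
\DeclareMathOperator{\tr}{tr}

\title{Collective excitations of a Bose gas at fixed density:\\
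Euler's equations with the quantum equation of state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the hydrodynamics of a three-dimensional Bose gas at zero temperature
from the many-body Schr\"odinger equation. The density is of order $\rho$, and
the pair potential is $v/\rho$, with $v$ smooth, repulsive and of positive type.
The hydrodynamic limit is taken with $\rho$ large but \emph{fixed}. We prove that
the density and the current follow the smooth, vacuum-free solutions of the
compressible Euler equations with the pressure of the \emph{exact many-body
ground state}, up to an error exponentially small in a power of $\rho$. Thus
Landau's hydrodynamics, including the relation between sound speed and
compressibility, holds to all orders beyond mean field theory. We assume neither
ergodicity nor condensation, and we add no noise. The proof extends the
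non-unitary transformation by a pair kernel to kernels of high order. It uses
them to show that the stress differs from the ground state pressure by a time
derivative and a term controlled by the excess energy.
\end{abstract}

\section{Introduction}

Since Landau~\cite{Landau}, the slow collective motion of a Bose gas at zero
temperature has been described by the Euler equations of a compressible fluid.
The interaction enters only through the ground state energy as a function of the
density. The collective modes of trapped condensates are computed in this
way~\cite{Stringari}, and so are their frequency shifts beyond mean field
theory~\cite{PS}. The description rests on a hypothesis: when a fluid element is
compressed and sheared, its microscopic correlations readjust to those of the
ground state at the new density. This has to happen under a unitary evolution,
in a system without a spectral gap.

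Grillakis, Margetis and Sorokanich~\cite{GMS} describe these correlations through
Wu's non-unitary transformation~\cite{Wu}, whose pair kernel solves a Riccati
equation. They start from a heuristic quadratic Hamiltonian at finite particle
number, and suggest that further kernels could account for the neglected terms.
Our goal is to construct such kernels for the full Hamiltonian, uniformly in the
volume, and to use them to establish Landau's hypothesis for a dense, weakly
coupled gas. We obtain the following results.

\begin{itemize}
\item A non-unitary transformation, written in density variables, determines the
ground state energy in the thermodynamic limit with an error smaller than every
power of the coupling.
\item An operator inequality, valid for \emph{all} many-body states, compares the
stress tensor with the ground state pressure. It takes the place of the ergodic
hypothesis.
\item The Euler equations govern the Schr\"odinger evolution on macroscopic scales
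of space and time, again with an error smaller than every power of the coupling.
The flow may have large amplitude and vorticity, and may be driven by an external
potential.
\end{itemize}

There are limitations. At fixed coupling the error is very small, but we do not
prove that it vanishes. The solution must be smooth and have positive density, so
shocks and the edge of a trapped cloud are excluded. We do not treat hard cores.

\subsection{Motivation: Why is the energy not enough?}

Let $\cE$ be the energy of the state in excess of the local ground state energy
prescribed by an Euler flow. Its rate of change is the work done by the
difference between the actual stress and the ground state pressure. The
variational principle bounds this difference by $C\sqrt{\cE}$. No better bound
holds for general states, because pairs of phonons can be created coherently.
The inequality $\dot\cE\le C\sqrt{\cE}$ does not keep $\cE$ small.

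We show that the terms of size $\sqrt{\cE}$ form the time derivative of an
extensive observable. They therefore average out over macroscopic times. What
remains is of order $\cE\log(1/\cE)$, down to an exponentially small threshold,
and this suffices.

\subsection{On related past works}

The closest work is that of Nachtergaele and Yau~\cite{NY}. They derive the Euler
equations for Fermions at fixed density, under unproved assumptions that include
ergodicity. For classical particles, Olla, Varadhan and Yau~\cite{OVY} obtain
ergodicity by adding noise. Deng, Hani and Ma~\cite{DHM} reach the Euler equations
from classical hard spheres through the Boltzmann equation, with the pressure of
an ideal gas.

Unconditional derivations of fluid equations from quantum dynamics have been
given in combined mean field and semiclassical limits~\cite{GP,Ros,CSWZ}. There
the correlations do not contribute to the limiting equation. For the Bose gas at
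high density, sound waves and Bogoliubov dynamics are derived
in~\cite{DFPP,PPS}, in volumes limited in terms of the density. Corrections to
mean field dynamics at fixed size appear in~\cite{GMM,BPPS}. We know of no earlier
unconditional derivation in which the hydrodynamic limit comes first and even the
first quantum correction to the pressure is resolved.

For the static problem, that correction is established in various regimes
in~\cite{GS,FS,BBCOS}. A proof of condensation in the thermodynamic limit has
recently appeared~\cite{OAI}; we do not use it. Gavoret and
Nozi\`eres~\cite{GN} argued diagrammatically that the phonon velocity is given by
the compressibility to all orders. Derezi\'nski and Pettinari~\cite{DP} compute
the first perturbative correction to this velocity in our regime.

Several ideas below are classical. Expansions of the logarithm of the ground
state in density fluctuations go back to Bogoliubov and Zubarev~\cite{BZ}; see
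also~\cite{Feenberg}. The relative energy method follows~\cite{Daf,Yau,Brenier}.
Subtracting a time derivative from a current is the principle of Varadhan's
non-gradient method~\cite{Var}, and our corrector resembles the backflow of
Feynman and Cohen~\cite{FC}. We handle the logarithmic loss in the manner of
Yudovich~\cite{Yud}.

\subsection{Notation and terminology}

\begin{itemize}
\item $\TT_L=\RR^3/L\mathbb Z^3$, and objects on $\TT_L$ are extended periodically.
Integrals, $L^r$ norms and pairings $\la f,g\ra=\int fg$ of such objects are taken
over $\TT_L$. For a vector or number, $\la x\ra=(1+|x|^2)^{1/2}$. For an operator,
$\la\,\cdot\,\ra$ is its expectation. We put $\{g,p\}=g\cdot p+p\cdot g$.
\item $\widehat f(p)=\int e^{-ip\cdot x}f(x)\,dx$. A function of $p$ also denotes
the corresponding multiplier, and $v\eta=v*\eta$. We fix a smooth even function
$0\le\phi\le1$, equal to $1$ for $|p|\le1$ and to $0$ for $|p|\ge2$, and put
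$\phi_b=\phi(p/b)$.
\item The operators $\nabla,\dv,\Delta$ act on $\RR^3$, whereas $\bN,\Div,\bD$ act
on the configuration space $\TT_L^N$. Also, $p_j=-i\nabla_j$ and $X_j=x_j/L$.
\item We fix an even function $w\asymp\la x\ra^{-4}$ with integral $1$ and
$|\partial^\alpha w|\le C_\alpha w$, such that $\widehat w$ is supported in a small
ball on which $\vh\ge\vh(0)/2$. (Convolve $\la x\ra^{-4}$ with a nonnegative
band-limited function.) We put $w_t=\la t\ra^{-3}w(\cdot/\la t\ra)$.
\item $\vartheta$ is a smooth decreasing function, equal to $1$ on $(-\infty,2]$
and to $0$ on $[3,\infty)$.
\item A compact interval $I\subset(0,\infty)$ is fixed. Constants $C,c>0$ depend
only on $v$ and $I$, and $\rho$ is larger than such a constant. The symbol $o(1)$
refers to $L\to\infty$ with everything else fixed.
\end{itemize}

\subsection{Paper organization}

Section~\ref{sec:results} states the results. The transformation is constructed
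in Sect.~\ref{sec:U} and applied to the energy in Sect.~\ref{sec:energy}.
Section~\ref{sec:stress} contains the inequality for the stress, and
Sect.~\ref{sec:hydro} the hydrodynamic limit. Open problems are collected in
Sect.~\ref{sec:conclusion}.

\section{Hamiltonian model, main results, and methodology}\label{sec:results}

In this section we specify the model and state the two theorems. The Hamiltonian
acts on symmetric functions in $L^2(\TT_L^N)$ and reads
\[
H=\sum_{j=1}^Np_j^2+\cV,\qquad \cV=\frac1\rho\sum_{i<j}v_L(x_i-x_j),
\]
where $v_L$ is the periodization of $v$. We assume that $v$ is a nonzero even
Schwartz function and that, for some $\nu>0$,
\[
v\ge0,\qquad \vh\ge0,\qquad |\vh(p)|+|\nabla\vh(p)|\le Ce^{-|p|^\nu}.
\]
Gaussians and many compactly supported potentials qualify. The size of $v$ is
arbitrary.

\subsection{The equation of state}

Let $e_\rho(a)$ be the thermodynamic limit~\cite{Ruelle} of
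$(\rho L^3)^{-1}\inf\operatorname{spec}H$ as $L\to\infty$ and $N/(\rho L^3)\to a$.
This function is convex, but it is not known to be smooth. The first theorem
supplies a smooth version.

\begin{theorem}\label{thm:eos}
There is $\kappa>0$ such that for every large $\rho$ there is a real-analytic
function $e$ with $|e_\rho-e|\le\exp(-4\rho^{2\kappa})$ on a fixed neighborhood of
$I$. In every $C^l$ norm,
\begin{equation}\label{eq:eos}
e(a)=\frac{\vh(0)}2a^2+\frac1{2\rho}\int_{\RR^3}
\Big(\sqrt{p^4+2ap^2\vh}-p^2-a\vh\Big)\frac{dp}{(2\pi)^3}+O(\rho^{-5/4}).
\end{equation}
\end{theorem}

We put $P(a)=ae'(a)-e(a)$. By convexity, $P$ differs on $I$ from the exact
pressure, computed with either one-sided derivative of $e_\rho$, by
$O(\exp(-2\rho^{2\kappa}))$.

\subsection{The hydrodynamic limit}

Let $V(X,\tau)$ be a smooth external potential on $\TT_1\times[0,\tau_*]$. Let
$\Psi(t)$ solve
\[
i\partial_t\Psi=\Big(H+\sum_jV(X_j,t/L)\Big)\Psi ,
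\]
with normalized initial data in the domain of $H$ and $N\le2\rho L^3\max I$. The
particles have mass $1/2$, so the Euler equations are
\begin{equation}\label{eq:euler}
\partial_\tau a+\dv(au)=0,\qquad
\partial_\tau u+u\cdot\nabla u+2\nabla\big(e'(a)+V\big)=0 .
\end{equation}
With $\pi_j=p_j-\frac12u(X_j,\tau)$, the \emph{relative energy} of $\Psi(L\tau)$ is
\[
\cE_L(\tau)=\frac1{\rho L^3}\Big\la\sum_j\pi_j^2+\cV-\sum_je'\big(a(X_j,\tau)\big)
\Big\ra+\int_{\TT_1}P(a)\,dX .
\]
We call the initial states \emph{well prepared} if
$\limsup_{L\to\infty}\cE_L(0)\le\exp(-\rho^{2\kappa})$.

\begin{theorem}\label{thm:euler}
Let $\rho$ be large. Let $(a,u)$ be a smooth solution of~\eqref{eq:euler} on
$\TT_1\times[0,\tau_*]$ with $a\in I$ and $\tau_*\|Du\|_\infty\le c\log\rho$.

\textbf{(i)} If the initial states are well prepared, then for every
$\tau\le\tau_*$
\[
\limsup_{L\to\infty}\cE_L(\tau)\le\exp(-\rho^\kappa).
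\]
Moreover, for every smooth function $f$ and vector field $g$ with $|f|,|g|\le1$,
\[
\limsup_{L\to\infty}\bigg|\frac1{\rho L^3}\Big\la\sum_j\big(f(X_j)+\{g(X_j),p_j\}\big)
\Big\ra-\int_{\TT_1}a\,(f+g\cdot u)\bigg|
\le C(1+\|u\|_\infty)\exp(-\rho^\kappa/2),
\]
where the expectation is taken in $\Psi(L\tau)$.

\textbf{(ii)} Well-prepared states exist for every such solution. If initially
$u=0$ and $e'(a)+V$ is constant, then the exact ground states of
$H+\sum_jV(X_j,0)$ with $N/(\rho L^3)\to\int a$ are well prepared.
\end{theorem}

\begin{remark}
The sound speed of~\eqref{eq:euler} is $\sqrt{2ae''(a)}$, and
Theorem~\ref{thm:euler} resolves waves of any amplitude well above
$\exp(-\rho^\kappa/2)$. By~\eqref{eq:eos}, the first correction to this speed
agrees, after a change of units, with the phonon velocity found in~\cite{DP}.
\end{remark}

\subsection{Parameters and density variables}\label{sec:method}

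We use the parameters
\[
\eps=\rho^{-1/2},\qquad 8\rho^\kappa\le\Lambda\le\Lambda_*:=8\rho^{2\kappa},\qquad
\gamma=e^{-\Lambda},\qquad K=\Lambda^2 .
\]
We expand up to order $\eps^\Lambda$, with $\gamma$ as infrared cutoff, and regard
density fluctuations as large when they exceed $K$. Each order will cost a factor
$\Lambda^C$. Finitely many exponents $C$ occur, and none depends on $\kappa$. We
choose $\kappa$ last, so that $\eps\Lambda^C\le\eps^{1/2}$ for all of them.

The replacement $(\rho,v)\mapsto(a\rho,av)$ leaves $H$ unchanged. We therefore
carry out the constructions at $a=1$. They are uniform for $a$ in a compact
neighborhood of $I$. Put
\[
n=\eps^2\sum_j\delta_{x_j}=1+\eps\eta,\qquad \bar n=w*n .
\]
The number $N$ is arbitrary, and $\int\eta=\eps(N-\rho L^3)$. We have
\begin{equation}\label{eq:V}
\cV=\tfrac12\la\eta,v\eta\ra+\vh(0)\big(N-\tfrac12\rho L^3\big)-\frac{v_L(0)}{2\rho}N,
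\qquad \rho\int\bar n^2\le C(\cV+N).
\end{equation}
On functionals and fields, a prime denotes $\delta/\delta\eta$. Let $F$ be a
functional, and let $Y_j=\eps y(x_j)$, where the field $y$ depends on $\eta$. The
chain rule gives the exact identities
\begin{equation}\label{eq:chain}
\begin{gathered}
\nabla_jF=\eps\nabla F'(x_j),\qquad
\nabla_iY_j=\eps\delta_{ij}\nabla y(x_j)+\eps^2\nabla_2y'(x_j,x_i),\\
\Div Y=\int\eta\dv y+\int n\ctr y,\qquad \ctr y(x):=\nabla_2\cdot y'(x,x),
\end{gathered}
\end{equation}
where $\nabla_2$ acts on the second argument.

\section{Construction of the non-unitary transformation}\label{sec:U}

In this section we seek a functional $U$ for which $e^{-U}$ is almost an
eigenfunction. With $y=\nabla U'$, identities~\eqref{eq:chain} give
\begin{equation}\label{eq:conj}
\begin{gathered}
e^U\big(-\bD+\tfrac12\la\eta,v\eta\ra\big)e^{-U}=-\bD+2\bN U\cdot\bN+\cW,\\
\cW[\eta]=\int\eta\dv y+\int(1+\eps\eta)\big(\ctr y-|y|^2\big)+\tfrac12\la\eta,v\eta\ra .
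\end{gathered}
\end{equation}
We want $\cW$ to be almost constant. The quadratic terms lead to a Riccati
equation, and the remaining terms to a triangular system for higher kernels.

\subsection{Riccati equation and kernel bounds}

Until the end of Sect.~\ref{sec:stress} we replace $\vh$ in $\la\eta,v\eta\ra$ by
$\phi_{b_0}\vh$, where $b_0=\Lambda^{2/\nu}$. Its Schwartz seminorms are bounded
uniformly. The discarded symbol and its gradient are at most
$\gamma^3\la p\ra^{-20}$. Its contribution to each quantity below is at most
$\gamma(L^3+\|\xi\|_2^2)$, with $\xi$ as in~\eqref{eq:T}, and is absorbed by the
stated errors.

Let $\omega=\sqrt{p^4+2p^2\vh}$. The pair kernel $k=\frac12(\omega/p^2-1)$ solves
\[
p^2k+p^2k^2=\tfrac12\vh ,
\]
and $\frac12\vh\le k\omega\le\vh$. We regularize it by setting
\[
k_*=\frac{k\omega}{\omega+\gamma},\qquad \tom=p^2(1+2k_*),\qquad
U_0=\tfrac12\la\eta,k_*\eta\ra,\qquad S_t=e^{-t(\omega+\gamma)} .
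\]
The residual of the Riccati equation is then nonnegative:
\begin{equation}\label{eq:r}
r:=\tfrac12\vh-p^2k_*-p^2k_*^2=\gamma k_*\frac{1+k+k_*}{1+2k}
\in\big[\tfrac12\gamma k_*,\gamma k_*\big].
\end{equation}
We measure the size of $\eta$ through
\begin{equation}\label{eq:T}
\xi=T\eta,\qquad T=\big(\vh-p^2k+c_0\la p\ra^{-18}\omega\big)^{1/2}.
\end{equation}
The small constant $c_0$ is fixed in Sect.~\ref{sec:lower}. For a multiplier $m$
whose kernel $\check m$ is a measure, put
$\|m\|_W=\int_{\RR^3}(1+\gamma|x|)^{1/2}|\check m|$. This norm is
submultiplicative.

\begin{lemma}\label{lem:kernels}
For fixed $\alpha$ and $l$ the following bounds hold.
\begin{enumerate}
\item[(a)] $\|p^\alpha S_t\|_W\le C\min(t^{-|\alpha|/2},t^{-|\alpha|})e^{-\gamma t/2}$
and $\|(\omega+\gamma)^lS_t\|_W\le Ct^{-l}e^{-\gamma t/2}$.
\item[(b)] For $l\le12$, the kernel of $J_t:=\la p\ra^{-16}S_t$ obeys
$|\nabla^l\check J_t|\le C\la t\ra^{-l}e^{-\gamma t}w_t$.
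\item[(c)] $\|\omega-\tom\|_W\le C\gamma$ and
$\|\la p\ra^lpk_*\|_W+\|\la p\ra^l(p\otimes p)k_*^2\|_W\le C\Lambda$. The quotients
of $p^2$, $\omega$ and $\tom$ by $\omega+\gamma$ have $W$ norm at most $C$.
\item[(d)] $\|(\la p\ra^8T)^{\pm1}\|_W\le C$ and $|\check T|+|\nabla\check T|\le Cw$.
Also $\|T(g\eta)\|_r\le C\|g\|_{C^8}\|T\eta\|_r$ for $1\le r\le\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a bounded symbol \emph{conical} if it decreases rapidly with all derivatives
and $|\partial^\alpha m|\le C|p|^{1-|\alpha|}$ for $|\alpha|\ge1$, $|p|\le1$. A
dyadic decomposition shows that its kernel is $O(\la x\ra^{-4})$. We have
$\omega=|p|\,c_1(p)$, with $c_1$ smooth and $c_1\asymp\la p\ra$. For $t\ge1$ the
symbols $(tp)^\alpha(t\omega)^le^{-t\omega}$ are uniformly conical as functions of
$tp$. For $t\le1$ write $e^{-t\omega}=e^{-tp^2}e^{-t(\omega-p^2)}$, where
$\omega-p^2$ is conical. This proves (a) and (b).

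The symbols $\la p\ra^lk\omega$ and $1-p^2/\omega$ are conical. Thus (c) follows
from (a) and
\[
\frac1{\omega+\gamma}=\int_0^\infty S_t\,dt,\qquad
\frac1{(\omega+\gamma)^2}=\int_0^\infty tS_t\,dt,\qquad
\omega-\tom=\gamma\Big(1-\frac{p^2}\omega\Big)\Big(1-\frac\gamma{\omega+\gamma}\Big).
\]
Finally, $T^2\ge\frac12\vh+c_0\la p\ra^{-18}\omega\ge c\la p\ra^{-16}$. Hence
$(\la p\ra^8T)^{\pm1}$ is the sum of a constant, a conical symbol and a smooth
symbol of order $-2$. This gives the first two bounds in (d). For the last one,
write $\eta=(1-\Delta)^4f$ and apply the Leibniz rule.
\end{proof}

\subsection{Kernels of higher order}\label{sec:fields}

A \emph{polynomial field} of degree $m$ is an expression
$F[\eta](x)=\int\eta(x-z_1)\cdots\eta(x-z_m)f(dz)$, with $f$ a finite measure on
$\RR^{3m}$. We define
\[
\|F\|=\lambda^m\sup_{t_1,\dots,t_m\ge0}\int
\big(1+\gamma\operatorname{diam}\{0,z_1,\dots,z_m\}\big)^{1/2}
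\big|(S_{t_1}\otimes\dots\otimes S_{t_m})f\big| ,
\]
and add the norms of different degrees. Here $\lambda$ is a large fixed power of
$\Lambda$. The supremum prevents the loss of a factor $C^m$ at each use of the
semigroup. The following rules are consequences of Fubini's theorem.
\begin{itemize}
\item The norm is submultiplicative, and $\|\eta\|\le C\lambda$.
\item Substituting $S_t\eta$ for $\eta$ does not increase the norm. A multiplier
acting on $F$, or on one factor $\eta$, multiplies it by at most its $W$ norm.
\item $\|(\int F)'\|\le m\lambda^{-1}\|F\|$.
\item Replacing one factor $\eta(x-z_i)$ by a function of $z_i$ bounded by $\alpha$
multiplies the norm by at most $\alpha/\lambda$.
\end{itemize}
The functional $\int F$ depends only on the symmetrization of $\widehat f$ on
$\{\sum p_i=0\}$, which we call its \emph{symbol}. It has \emph{band} $b$ if the
symbol is supported in $\sum|p_i|\le b$. Any factor $\eta$ may then be replaced by
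$\phi_b\eta$. All our degrees and bands are at most $\Lambda^C$.

Let $\cD$ multiply the symbol by $\sum_i(\omega(p_i)+\gamma)$, and let
$\widetilde\cD$ multiply it by $\sum_i\tom(p_i)$. Then
$\cD^{-1}\int F=\int_0^\infty\int F[S_t\eta]\,dt$. By the rules and
Lemma~\ref{lem:kernels}(a), for large $\lambda$,
\begin{equation}\label{eq:half}
\Big\|\nabla\Big(\cD^{-1}\!\int F\Big)'\Big\|\le\frac{C\Lambda m}\lambda\|F\|
\le\tfrac12\|F\|,\qquad
\|\ctr y\|\le\frac{Cmb^4}\lambda\|y\|\le\tfrac12\|y\| .
\end{equation}
In the second bound one factor of $y$ is replaced by $\nabla\check\phi_b$, so this
is the contraction on $\RR^3$. On $\TT_L$ the kernel $\nabla\check\phi_b$ is
periodized. Because of the weight in the norm, this changes the $L^1$ norm of the
kernels by at most $\Lambda^C(\gamma L)^{-1/2}\|y\|$.

Suppose that $m\ge2$ and $\|T\zeta\|_\infty\le K$. Estimating two factors in $L^2$
and the rest in $L^\infty$, and using $T^2/(\omega+\gamma)\le C(k_*+T^2)$, we get
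\begin{equation}\label{eq:low}
\Big|\int F[S_t\zeta]\Big|\le\Lambda^{Cm}\|F\|\,\|S_tT\zeta\|_2^2,\qquad
\int_0^\infty\|S_tT\zeta\|_2^2\,dt\le C\big(U_0[\zeta]+K^2L^3\big).
\end{equation}

\begin{lemma}\label{lem:U}
There are a real functional $U=\sum_{0\le j\le\Lambda}\eps^jU_j$ and real numbers
$e_0,e_1$, all independent of $L$, with the following properties. The functional
$U_j$ has degree at most $j+2$ and band $8b_0(j+1)$. With $y_j=\nabla U_j'$,
\[
\|y_j\|\le\Lambda^{C(j+1)},\qquad
|e_1|+\Big|e_0-\int_{\RR^3}p^2k\,\frac{dp}{(2\pi)^3}\Big|\le\eps\Lambda^C .
\]
If $L\ge\gamma^{-4}$ and $\zeta$ is a real periodic distribution with
$\|T\zeta\|_\infty\le K$, then at $\zeta$
\begin{equation}\label{eq:W}
|U-U_0|+\frac1\gamma\Big|\cW-e_0L^3-e_1\!\int\zeta-\la\zeta,r\zeta\ra\Big|
\le\eps\Lambda^C(U_0+L^3).
\end{equation}
\end{lemma}

\begin{proof}
The coefficient of $\eps^0$ in $\cW$ is $\la\eta,r\eta\ra+L^3\ctr y_0$. For
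$1\le j\le\Lambda$ the coefficient of $\eps^j$ is $-\widetilde\cD U_j+\int F_j$,
where
\[
F_j=\ctr y_j+\eta\ctr y_{j-1}-\sum_{i=1}^{j-1}y_i\cdot y_{j-i}
-\eta\sum_{i=0}^{j-1}y_i\cdot y_{j-1-i}.
\]
Using contractions on $\RR^3$, we define $U_j=\cD^{-1}\int[F_j]_{\ge2}$, where the
bracket keeps the degrees at least $2$. Contraction lowers the degree, so this
determines $U_j$ from degree $j+2$ downward. The discarded terms, together with
$\ctr y_0$, define $e_0L^3+e_1\int\eta$.

The momentum of an explicit factor $\eta$ in $F_j$ is the sum of the momenta
removed by differentiation. Hence the band is subadditive, and by induction $U_j$
has band $8b_0j$ for $j\ge1$. By~\eqref{eq:half}, the sums
$A_l=\sum_{j=1}^l\theta^j\|y_j\|$ obey
\[
A_l\le A_{l-1}^2+C\theta\lambda\big(1+\|y_0\|+A_{l-1}\big)^2 .
\]
Since $\|y_0\|\le C\Lambda\lambda$, a choice $\theta=\Lambda^{-C}$ gives
$A_l\le1/2$ for all $l$. This proves the bounds on $y_j$, and with them the bounds
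on $F_j$, $e_0$ and $e_1$.

Estimate~\eqref{eq:low} now bounds $U-U_0$. The remainder in $\cW$ has three
parts. The first is $(\cD-\widetilde\cD)(U-U_0)$. It obeys the same bound as
$U-U_0$ with an extra factor $\gamma$, because $\|\omega+\gamma-\tom\|_W\le C\gamma$.
The orders above $\Lambda$ contribute at most $\gamma^2L^3$. Periodizing the
contractions contributes at most $\Lambda^C\gamma^{3/2}L^3$.
\end{proof}

\section{Ground state energy: Lower and upper bounds}\label{sec:energy}

Lemma~\ref{lem:U} applies only when the density fluctuations are moderate
everywhere, which is never typical in a very large box. In this section we treat
large fluctuations, first by truncation and then by a stopping argument.

\subsection{Lower bound}\label{sec:lower}

With $q=\lceil2\Lambda\rceil$, put
\[
\chi(s)=s\big(1+(s/K)^{2q}\big)^{-1/(2q)},\qquad \psi(s)=s-\chi(s).
\]
Then $|\chi|\le K$, and both functions have the sign of $s$. We split
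$\eta=\zeta+\sigma$, where $T\zeta=\chi(\xi)$ and $T\sigma=\psi(\xi)$, and we
abbreviate $\psi(\xi)$ to $\psi$. All errors will be compared with
\[
\cG=\int\xi\psi+\gamma U_0[\zeta]+\gamma^{1/2}L^3 .
\]
Let $\theta=\min(1,(s/K)^{2q})$. Then $0\le\psi'(s)\le2\theta$ and
$\psi(s)/s\ge c\theta/q$, while $\theta\le\gamma^2$ for $|s|\le K/2$. On the set
$E=\{\bar n>2\}$ we have $\bar n\le C\eps\,w*\sigma$, since $|w*\zeta|\le CK$. It
follows that
\begin{equation}\label{eq:G}
K\|\psi\|_1+\|\psi\|_2^2\le C\cG,\qquad \int\psi'(\xi)\le C\Lambda^{-3}\cG,\qquad
\int_E\bar n^2\le C\eps^2\cG .
\end{equation}

Let $y=\sum_j\eps^jy_j$, evaluated at $\zeta$, and put
\[
Y_j=\eps\,y[\zeta](x_j),\qquad Q=\bN+Y .
\]
We write $\bN Y=\bN^0Y-R$, where $\bN^0Y$ is computed from~\eqref{eq:chain} as if
$\delta\zeta/\delta\eta$ were the identity. Thus
\[
R_{ij}=\eps^2\int\psi'(\xi(x))\;\nabla\check T(x_i-x)\otimes(y'T^{-1})(x_j,x)\,dx .
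\]
By Lemmas~\ref{lem:kernels} and~\ref{lem:U}, the kernel of $y'T^{-1}$ is dominated
by $m*w$ for some $m\ge0$ with $\|m\|_1\le C\Lambda$. The matrix $R$ is an integral
of matrices of rank one, so its trace norm satisfies
\begin{equation}\label{eq:R}
\|R\|_{\rm tr}\le C\int\psi'(\xi)\,(\Lambda\bar n+m*\bar n)\le C\Lambda^{-2}\cG .
\end{equation}

\begin{proposition}\label{prop:lower}
There are numbers $e_\Lambda(a)$ and $\mu_\Lambda(a)$ such that, for all large $L$
and every $N$,
\[
\cH_a:=H-\rho L^3e_\Lambda(a)-\mu_\Lambda(a)(N-\rho aL^3)+\gamma^{1/2}L^3
\ \ge\ c\,(Q^*Q+\cG).
\]
The same holds if the period lattice is deformed by a matrix close to the identity.
\end{proposition}

\begin{proof}
We add to $Y$ a term that extracts kinetic energy from the large fluctuations. Put
\[
\bar\sigma=\la p\ra^{-8}\sigma,\qquad
h=c_0\nabla\la p\ra^{-10}\big(\vartheta(\bar n)\bar\sigma\big),\qquad
\widetilde Y_j=Y_j-\eps h(x_j),\qquad \widetilde Q=\bN+\widetilde Y .
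\]
Then $-\bD=\widetilde Q^*\widetilde Q+\Div\widetilde Y-|\widetilde Y|^2$.
By~\eqref{eq:chain},
\begin{align*}
\Div\widetilde Y-|\widetilde Y|^2+\tfrac12\la\eta,v\eta\ra
&=\cW[\zeta]+{\rm I}+{\rm II},\\
{\rm I}&=\int\sigma\dv y_0+\la\sigma,v\zeta\ra+\tfrac12\la\sigma,v\sigma\ra
-\int\eta\dv h+2\int y_0\cdot h-\int n|h|^2,\\
{\rm II}&=\int\sigma\dv(y-y_0)+\eps\int\sigma(\ctr y-|y|^2)
+2\int(y-y_0+\eps\eta y)\cdot h\\
&\qquad-\tr R-\int n\ctr h .
\end{align*}

{\bf Step 1.} We estimate II. By Lemma~\ref{lem:kernels}(d), we have
$\|T^{-1}h\|_r\le C\|\psi\|_r$. Hence the first three terms are at most
$\eps\Lambda^C(\|\psi\|_1+\|\psi\|_2^2)$. Differentiating $h$ gives
$|\int n\ctr h|\le C\int\bar n\psi'(\xi)+C\eps\|\psi\|_1$. In view of~\eqref{eq:G}
and~\eqref{eq:R}, $|{\rm II}|\le C\Lambda^{-2}\cG$.

{\bf Step 2.} We bound I from below. In this step $C_1$ and $c_2$ denote constants
independent of $c_0$. The two terms linear in $h$ add up to
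\[
c_0\big\la\la p\ra^{-10}(p^2\sigma+\tom\zeta),\ \vartheta(\bar n)\bar\sigma\big\ra .
\]
On $E$ we have $|\bar\sigma|\le C_1\bar n/\eps\le C_1w*\sigma$. The support of
$\widehat w$ therefore gives $\|1_E\bar\sigma\|_2^2\le C_1\la\sigma,v\sigma\ra$.
Consequently, replacing $\vartheta$ by $1$ costs at most
\[
c_0\|\bar\sigma\|_2\|1_E\bar\sigma\|_2+CK\|1_E\bar\sigma\|_1
\le\tfrac14\la\sigma,v\sigma\ra+C_1c_0^2\|\bar\sigma\|_2^2+CK\eps\cG .
\]
By Cauchy--Schwarz,
$\int n|h|^2\le C_1c_0^2\int\bar n\vartheta(\bar n)^2\bar\sigma^2\le C_1c_0^2\|\bar\sigma\|_2^2$.

The remaining mixed terms are
$\la\sigma,(\vh-p^2k_*+c_0\la p\ra^{-18}\tom)\zeta\ra$. Up to $C\gamma K\|\psi\|_1$,
this equals $\la\sigma,T^2\zeta\ra=\int\psi\chi(\xi)\ge0$. This sign is the reason
for the choice~\eqref{eq:T}. Thus
\[
{\rm I}\ge\int\psi\chi(\xi)
+\big\la\sigma,(\tfrac14\vh+c_0p^2\la p\ra^{-18})\sigma\big\ra
-C_1c_0^2\|\bar\sigma\|_2^2-C\Lambda^{-2}\cG .
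\]
The second term is at least $c_2c_0\|\bar\sigma\|_2^2$. We fix $c_0$ so small that
it is at least twice the third. Then ${\rm I}\ge c\int\xi\psi-C\Lambda^{-2}\cG$.

{\bf Step 3.} By~\eqref{eq:r} and~\eqref{eq:W},
\[
\cW[\zeta]\ge e_0L^3+e_1\int\eta+\tfrac12\gamma U_0[\zeta]-\eps\Lambda^C\cG .
\]
Also $Q^*Q\le2\widetilde Q^*\widetilde Q+2\int n|h|^2\le2\widetilde Q^*\widetilde Q+C\cG$.
The difference $v_L(0)-v(0)$ is negligible, since $N/\rho\le2L^3+\cG$.
Now~\eqref{eq:V} gives the assertion at $a=1$, with
$\mu_\Lambda(1)=\vh(0)-v(0)/(2\rho)+\eps e_1$. After undoing the scaling of
Sect.~\ref{sec:method},
\begin{equation}\label{eq:eL}
e_\Lambda(a)=\tfrac12\vh(0)a^2+\rho^{-1}\big(e_0(a)-\tfrac12av(0)\big).
\end{equation}
The cubic shape of the torus played no role.
\end{proof}

\subsection{Upper bound}

\begin{proposition}\label{prop:upper}
Let $\ell=\gamma^{-4}$ and $N=\rho a\ell^3$. On $\TT_\ell$ we have
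$\inf\operatorname{spec}H\le\rho\ell^3e_\Lambda(a)+\gamma^{1/2}\ell^3$.
\end{proposition}

\begin{proof}
Take $a=1$, so that $\int\eta=0$. In this proof $U$ and $y$ are evaluated at
$\eta$ itself, and Lebesgue measure on $\TT_\ell^N$ is normalized. Put
\[
\Omega=\{\|\xi\|_\infty<K\},\qquad
\Omega_0=\{\|\xi\|_\infty\le\Lambda,\ U_0\le C\ell^3\}.
\]

{\bf Step 1.} Under Lebesgue measure, $\xi(x)$ is a sum of independent centered
variables bounded by $C\eps$, with total variance at most $C$. Bernstein's
inequality gives $\mathbb P(|\xi(x)|>\Lambda/2)\le2e^{-c\Lambda^2}$. The function
$\xi$ is Lipschitz with constant $CN$, so it suffices to test $e^{C\Lambda}$
points. The mean of $U_0$ is $\frac12\sum_{p\ne0}k_*(p)\le C\ell^3$. Hence
$\Omega_0$ has measure at least $1/2$.

By~\eqref{eq:W}, $\frac12U_0-\ell^3\le U\le2U_0+\ell^3$ on $\Omega$. Therefore
\[
Z_0:=\int_{\Omega_0}e^{-2U}\ge e^{-C\ell^3},\qquad
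\int_\Omega e^{U_0-2U}\le e^{2\ell^3}.
\]
Run the diffusion with generator $\bD-2\bN U\cdot\bN$ from the law
$Z_0^{-1}e^{-2U}1_{\Omega_0}$. Since $e^{-2U}$ is invariant, its density never
exceeds $Z_0^{-1}e^{-2U}$. Jensen's inequality gives
$\mathbb E[U_01_\Omega]\le C\ell^3$ at all times.

{\bf Step 2.} We show that, with probability at least $3/4$, the diffusion stays
in $\Omega$ until $t_*=1/\gamma$. By It\^o's formula,
\[
d\eta=\big(-\tom\eta+2\dv(y-y_0+\eps\eta y)\big)dt+d\mathcal M,
\]
where the martingale $\la f,\mathcal M\ra$ has quadratic variation
$2\int dt\int n|\nabla f|^2$. For $t\le t_*$, the multiplier $e^{-t\tom}$ is $S_t$
times a multiplier of bounded $W$ norm. Up to the exit time, Duhamel's formula and
Lemma~\ref{lem:kernels} therefore give
\[
\|\xi_t\|_\infty\le C\Lambda+\eps\Lambda^C+\|\mathcal Z_t\|_\infty,\qquad
\mathcal Z_t=\int_0^tTe^{-(t-s)\tom}\,d\mathcal M_s ,
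\]
where $\mathcal M$ is stopped at the exit time.

On $\Omega$ we have $\bar n\le2$, so $\int n|f|^2\le C\|f\|_{H^2}^2$. Since
$\tom\ge p^2$, the stochastic integral $\mathcal Z_t(x)$ has quadratic variation at
most $C\ell^{-3}\sum_p\la p\ra^4T^2\le C$. In the same way,
$\mathcal Z_t(x)-\mathcal Z_{t'}(x')$ has quadratic variation at most $Cd^2$, where
$d=\min(1,|x-x'|+|t-t'|^{1/2})$. The increments are thus sub-Gaussian for the
metric $d$. Dudley's inequality~\cite[Sect.~8.1]{Ver} bounds the expected supremum
of such a process by $C\int_0^1\sqrt{\log N_\delta}\,d\delta$, where $N_\delta$ is
the covering number. Hence $\mathbb E\sup|\mathcal Z|\le C\sqrt\Lambda$. Since
$K=\Lambda^2$, the claim follows.

{\bf Step 3.} With probability at least $1/2$, the diffusion stays in $\Omega$ and
$\int_0^{t_*}U_0\,dt\le Ct_*\ell^3$. On this event~\eqref{eq:W} gives
$\int_0^{t_*}\cW\,dt\le t_*(e_0+\gamma\Lambda^C)\ell^3$. Let $E'$ be the lowest
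eigenvalue of $H'=-\bD+\frac12\la\eta,v\eta\ra$. By~\eqref{eq:conj} and the
Feynman--Kac formula,
\[
e^{2\ell^3}e^{-t_*E'}\ge\big\la e^{-U}1_{\Omega_0},e^{-t_*H'}e^{-U}1_\Omega\big\ra
\ge\tfrac12Z_0\,e^{-t_*(e_0+\gamma\Lambda^C)\ell^3}.
\]
Thus $E'\le(e_0+\gamma\Lambda^C)\ell^3$, and~\eqref{eq:V} completes the proof.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:eos} and~\ref{thm:euler}(ii)}

Lemma~\ref{lem:kernels}(a),(c) and the recursion in Lemma~\ref{lem:U} remain valid
for $a$ in a complex neighborhood of $I$, since
$\operatorname{Re}\sqrt{p^2+2a\vh}\ge c\la p\ra$ there. Thus $e_\Lambda$ is
holomorphic. By~\eqref{eq:eL}, the bound on $e_0$ and Cauchy's estimates, it
satisfies~\eqref{eq:eos}. We define $e=e_{\Lambda_*}$.

Given smooth profiles $a$ and $u$, fill $\TT_L$ with cubes of side $\ell+2$, up to
a volume $o(L^3)$. Let $a_\alpha,u_\alpha$ be the values of the profiles at the
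center of cube $\alpha$. Take the ground state of
$\lfloor\rho a_\alpha\ell^3\rfloor$ particles on $\TT_\ell$, and multiply it by
$\prod_j\theta(x_j)e^{iu_\alpha\cdot x_j/2}$. Here $\theta$ is smooth and supported
in the cube, the $\ell\mathbb Z^3$ translates of $\theta^2$ sum to $1$, and
$\int|\nabla\theta|^2\le C\ell^2$.

The cutoff preserves the norm and adds at most $C\rho\ell^2$ to the kinetic energy
in the moving frame. It does not increase the interaction energy, because
$0\le v\le v_\ell$. The one-particle density is at most $C\rho$, so the interaction
with other cubes and with periodic images is at most $C\rho\ell^2$ per cube. For
$\Lambda=\Lambda_*$, Proposition~\ref{prop:upper} shows that the symmetrized
product of these states has $\limsup_L\cE_L\le\gamma^{1/2}/\rho+C/\ell$. It is
therefore well prepared.

If $u=0$, we can reach any $N$ with $N/(\rho L^3)\to\int a$ by adding
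$O(\rho L^3/\ell)$ particles in the constant state, each at cost $O(1)$. No
symmetrization is needed, since the Bosonic ground state is the absolute one. When
$e'(a)+V$ is constant, the ground state of $H+\sum_jV(X_j,0)$ minimizes $\cE_L(0)$
at fixed $N$. This proves Theorem~\ref{thm:euler}(ii).

For constant $a$ and any $\Lambda$, the same construction and
Proposition~\ref{prop:lower} give $|e_\rho-e_\Lambda|\le\gamma^{1/2}$. This proves
Theorem~\ref{thm:eos}. \qed

\medskip
Proposition~\ref{prop:lower} also gives
$e(a')\ge e(a)+\mu_\Lambda(a)(a'-a)-C\gamma^{1/2}$. Taking $a'=a\pm\gamma^{1/4}$,
we obtain
\begin{equation}\label{eq:mu}
|e_\Lambda-e|\le2\gamma^{1/2},\qquad |\mu_\Lambda-e'|\le C\gamma^{1/4}.
\end{equation}

\section{The stress tensor and its corrector}\label{sec:stress}

This section contains the main estimate. For a real $3\times3$ matrix $A$, put
$v_A(x)=-Ax\cdot\nabla v(x)$. The stress in direction $A$ is
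\[
\Sigma_A=2\sum_jp_j\cdot Ap_j+\frac1\rho\sum_{i<j}(v_A)_L(x_i-x_j).
\]

\begin{proposition}\label{prop:stress}
Let $|A|\le1$. There are numbers $P_0,P_1$ and a smooth translation-invariant
vector field $Z$ on $\TT_L^N$, with components bounded independently of $L$ and
$N$, such that $B=\frac12\sum_j\{Z_j,p_j\}$ satisfies
\begin{equation}\label{eq:stress}
\pm\Big(\Sigma_A+i[H,B]-\rho L^3P_0-P_1(N-\rho aL^3)\Big)\le C\Lambda\,\cH_a
\end{equation}
for all large $L$ and every $N$. Moreover,
\begin{equation}\label{eq:P}
|P_0-P(a)\tr A|+|P_1-P'(a)\tr A|\le C\Lambda\gamma^{1/8}.
\end{equation}
\end{proposition}

It is essential that only the first power of $\Lambda$ appears
in~\eqref{eq:stress}. Terms with a factor $\eps$ can be estimated generously, but
those of order $\eps^0$ must be examined individually. We first compute the
commutator, then solve for $Z$ without cutoffs, and finally insert the cutoffs.

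\subsection{Structure of the commutator}\label{sec:structure}

Let $M$ be the symmetric part of $\bN Z$. We have
\[
i[H,B]=2\bN^*M\bN-\tfrac12\bD\Div Z-Z\cdot\bN\cV,\qquad
\bN^*M\bN=Q^*MQ+\Div(MY)-Y\cdot MY .
\]
The second identity also applies to the symmetric part $A_s$ of $A$. Up to a linear
combination of $L^3$ and $N$ as in~\eqref{eq:V}, we therefore have
\begin{equation}\label{eq:split}
\Sigma_A+i[H,B]=2Q^*(A_s+M)Q-2(A_s+M):R+\cR_A+\cR_Z ,
\end{equation}
where
\begin{align*}
\cR_A&=2A_s:\bN^0Y-2Y\cdot AY+\tfrac12\la\eta,v_A\eta\ra,\\
\cR_Z&=(\bD Z+\bN\Div Z)\cdot Y+2M:\bN^0Y-2Y\cdot MY-\tfrac12\bD\Div Z-Z\cdot\bN\cV .
\end{align*}
We take $Z_j=\eps z(x_j)$ with $z=\nabla g$, for a scalar field $g[\eta]$. We expand
$\cR_Z$ by means of~\eqref{eq:chain}, which gives in particular
\begin{gather*}
\bD F=\int\eta\Delta F'+\int n\ctr\nabla F',\qquad Y\cdot\bN F=\int ny\cdot\nabla F',\\
Z\cdot\bN\cV=-\la\Delta g,v\eta\ra
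+\frac\eps2\iint\eta(x)\eta(x')\big(z(x)-z(x')\big)\cdot\nabla v(x-x') .
\end{gather*}
In the last term $x'$ ranges over $\RR^3$, and we write $z(x)-z(x')$ as a line
integral of $\nabla^2g$. After inserting $n=1+\eps\eta$, we obtain a fixed finite
number of integrals over at most two points. Each integral has
\begin{itemize}
\item a nonnegative power of $\eps$ and at most two explicit factors $\eta$;
\item at most two factors $y$, $\nabla y$ or $\nabla_2y'$;
\item exactly one of $g,g',g'',g'''$, carrying \emph{between two and four} spatial
derivatives in total.
\end{itemize}
The lower bound on the number of derivatives reflects the conservation of
momentum. It keeps the infrared losses logarithmic.

Consider the terms without explicit $\eps$, with $y$ replaced by $y_0$. Some of them
contain a contraction. These contain either $g'$ or $g'''$ and no factor $\eta$ or
$\zeta$, or else $g''$ and one such factor. We call them \emph{loop terms}. With
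$d_0=\dv y_0$, the five summands of $\cR_Z$ contribute the following other terms,
in order:
\begin{gather*}
-2\la\Delta d_0,g\ra-\la d_0,g'\Delta\eta\ra-\la\Delta\eta,g'd_0\ra,\qquad
2\la\Delta d_0,g\ra,\qquad -2\la d_0,g'd_0\ra,\\
-\tfrac12\la\Delta^2\eta,g\ra-\tfrac12\la\Delta\eta,g'\Delta\eta\ra,\qquad
\la\Delta v\eta,g\ra .
\end{gather*}
Their sum is
\begin{equation}\label{eq:R0}
\cR_0=-\tfrac12\la d,g'd\ra-\tfrac12\la\omega^2\eta,g\ra,\qquad d=\tom\zeta+p^2\sigma .
\end{equation}

\subsection{Solution without cutoffs}

A superscript ``pol'' will mean that $g$ is a polynomial field and that all fields,
explicit or not, are evaluated at $\zeta$. Then
$\cR_A^{\rm pol}=\sum_j\eps^j\int\Sigma_j$, where $\Sigma_j$ has degree at most
$j+2$ and norm at most $\Lambda^{C(j+1)}$. The nonconstant part of $\int\Sigma_0$
is $\la\zeta,s\zeta\ra$, with
\begin{equation}\label{eq:s}
s=-2(p\cdot Ap)k_*(1+k_*)+\tfrac12\widehat{v_A},\qquad
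\|\la p\ra^{32}s\|_\infty\le C,\qquad \|\la p\ra^{32}s\|_W\le C\Lambda .
\end{equation}

\begin{lemma}\label{lem:pol}
There is a polynomial field $\Phi=\sum_{0\le j\le\Lambda}\eps^j\Phi_j$ with the
following properties. The field $\Phi_j$ has degrees between $2$ and $j+2$ and norm
at most $\Lambda^{C(j+1)}$. The functional $\int\Phi_j$ has band $Cb_0(j+1)$, and
$\int\Phi_0=\la\eta,s\eta\ra$. For $g=(2\cD^{-2}\int\Phi)'$ and large $L$,
\[
\Big|\cR_A^{\rm pol}+\cR_Z^{\rm pol}-s_0L^3-s_1\int\zeta\Big|\le C\cG ,
\]
where the numbers $s_0,s_1$ do not depend on $L$, and $|s_1|\le\eps\Lambda^C$.
\end{lemma}

\begin{proof}
We take contractions on $\RR^3$; periodization changes the result by $o(L^3)$. Write
$\cR_Z^{\rm pol}-\cR_0^{\rm pol}=\sum_{i\ge0}\eps^i\int\cK_i\Phi$. The linear map
$\cK_0$ consists of the loop terms and lowers the degree by at least $2$. For
$i\ge1$, $\cK_i$ raises the degree by at most $i$. As in Lemma~\ref{lem:U}, $\cK_i$
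raises the band by at most $Cb_0i$.

To bound these maps, use $\cD^{-2}\int\Phi=\int_0^\infty t\int\Phi[S_t\eta]\,dt$. In
each term, at most four factors of $\Phi$ are replaced by kernels of
$\nabla^l\phi_bS_t$, attached to at most two integration points. For each point we
estimate one attached kernel in the $W$ norm, and we estimate the others in
$L^\infty$. The untouched factors of $\Phi$ only receive $S_t$, which costs nothing.
At least two derivatives are present, so the time integral is bounded by
\begin{equation}\label{eq:log}
\int_0^\infty t\la t\ra^{-2}e^{-\gamma t/2}\,dt\le C\Lambda .
\end{equation}
The rules of Sect.~\ref{sec:fields} now give $\|\cK_i\|\le\Lambda^{C(i+1)}$. They
also give $\|\cK_0\|\le\Lambda^C\lambda^{-2}$ with $C$ independent of $\lambda$, so
we may assume $\|\cK_0\|\le1/2$. The recursion
\[
\Phi_j=\Big[\Sigma_j+\cK_0\Phi_j+\sum_{i=1}^j\cK_i\Phi_{j-i}\Big]_{\ge2}
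\]
determines fields with the stated properties. The discarded degrees define $s_0$ and
$s_1$, and the orders above $\Lambda$ contribute at most $\gamma L^3$.

It remains to compare $\cR_0^{\rm pol}$ with $-\int\Phi$. By~\eqref{eq:R0}, its
symbol is that of $-\cD^{-2}\int\Phi$ multiplied by
$\sum_{i\ne l}\tom(p_i)\tom(p_l)+\sum_i\omega(p_i)^2$. By
Lemma~\ref{lem:kernels}(c), in degree $m$ this multiplier differs from that of
$\cD^2$ by $O(m^2)$ terms. Each is $\gamma(\omega(p_l)+\gamma)$ times at most two
one-variable multipliers of bounded $W$ norm. We use
$\|(\omega+\gamma)S_{t/2}\|_W\le C/t$ and argue as in~\eqref{eq:low}. The difference
is at most $C\gamma(U_0[\zeta]+K^2L^3)\le C\cG$. For $\Phi_0$ the constant comes
from the $L^\infty$ bound in~\eqref{eq:s}; the higher orders carry a factor
$\eps\Lambda^C$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:stress}}

We divide the proof into five steps.

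{\bf Step 1.} We define $Z$. Since $\int\Phi$ is band-limited, we can write
$2(\int\Phi)'[\eta]=J_0\Theta[J_0\eta]$ with a polynomial field
$\Theta=\sum_j\eps^j\Theta_j$. Here $\|\Theta_j\|\le\Lambda^{C(j+1)}$, and $\Theta_0$
is the multiplier $4\la p\ra^{32}s$. The field in Lemma~\ref{lem:pol} is then
$\int_0^\infty tJ_t\Theta[J_t\eta]\,dt$.

Let $K'$ be a large fixed power of $\Lambda$, chosen in Step 4. Let
$\beta(x)=K'\beta_1(x/K')$, where $\beta_1\in C_c^\infty(\RR)$ is the identity on
$[-1,1]$. Put $\vartheta_t=\vartheta(w_t*n)$ and
\[
g=\int_0^\infty t\,J_t\Big(\vartheta_t\,\Theta\big[\vartheta_t\beta(J_t\eta)\big]\Big)dt,
\qquad Z_j=\eps\nabla g(x_j).
\]
The cutoffs act \emph{after} the smoothing. Every particle derivative therefore
falls on $\check J_t$ or $w_t$, and gains a factor $\la t\ra^{-1}$. A derivative of
$\vartheta_t$ gains a factor $\eps$ in addition. Clearly
$\|\nabla g\|_{C^8}\le\Lambda^C/\gamma$ and $\|\nabla^2g\|_\infty\le\Lambda^C$.

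The cutoffs are active only on $E_t=\{|J_t\eta|>K'\}\cup\{w_t*n>2\}$. We have
$|J_t\zeta|+|w_t*\zeta|\le CK$, so Chebyshev's inequality gives
\begin{equation}\label{eq:Et}
|E_t|\le C\|\psi\|_2^2/K'^2 .
\end{equation}

{\bf Step 2.} We show that, for every configuration,
\begin{equation}\label{eq:M}
\|\bN Z\|_{\rm op}\le C\Lambda .
\end{equation}
The first term in~\eqref{eq:chain} has norm at most $\eps\Lambda^C$. For the second,
define $\mathcal I_t:\mathbb C^{3N}\to L^2$ by
\[
(\mathcal I_tb)(x)=\eps\,1_{\{w_t*n\le3\}}(x)\sum_j\nabla\check J_t(x_j-x)\cdot b_j .
\]
By Lemma~\ref{lem:kernels}(b) and Cauchy--Schwarz,
$|\mathcal I_tb(x)|^2\le C\la t\ra^{-2}e^{-2\gamma t}\sum_jw_t(x_j-x)|b_j|^2$. Hence
$\|\mathcal I_t\|\le C\la t\ra^{-1}e^{-\gamma t}$. The terms in which $\vartheta_t$ is
not differentiated form the matrix
$\int t\,\mathcal I_t^*\vartheta_t\Theta'\vartheta_t\beta'\mathcal I_t\,dt$.
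By~\eqref{eq:s}, $\Theta'$ has norm at most $C+\eps\Lambda^C$ on $L^2$. The other
terms have the same form, with $w_t$ in place of one $\check J_t$ and a middle
operator of norm at most $\eps\Lambda^C$. Now~\eqref{eq:log} gives~\eqref{eq:M}.

{\bf Step 3.} We begin the proof of
\begin{equation}\label{eq:remove}
|\cR_A-\cR_A^{\rm pol}|+|\cR_Z-\cR_Z^{\rm pol}|\le C\Lambda\cG .
\end{equation}
Insert $g$ into the expansion of Sect.~\ref{sec:structure}, and write each explicit
$\eta$ as $T^{-1}\xi$. This puts at most eight further derivatives on the adjacent
kernels, as allowed by Lemma~\ref{lem:kernels}(b). At fixed $t$, the contribution of
order $\eps^j$ is then a sum of integrals
\begin{equation}\label{eq:form}
\int\Gamma(x_1,\dots,x_m)f_1(x_1)\cdots f_m(x_m),\qquad m\le C(j+1).
\end{equation}
The kernels $\Gamma$ are translation invariant. Estimated as in Lemma~\ref{lem:pol},
their $L^1$ norms with one point fixed sum to at most
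$\Lambda^{C(j+1)}\la t\ra^{-2}e^{-\gamma t}$. Each $f_i$ is $\xi$, $\chi(\xi)$,
$\vartheta^{(l)}(w_t*n)$ or $\beta^{(l)}(J_t\eta)$, and $\xi$ occurs at most twice.

The corresponding term of $\cR_Z^{\rm pol}$ results from the substitutions
\[
\xi\to\chi(\xi),\qquad \vartheta\to1,\qquad \beta(J_t\eta)\to J_t\zeta,\qquad
\beta'\to1,
\]
with all other derivatives of cutoffs replaced by $0$. By~\eqref{eq:G}
and~\eqref{eq:Et}, each substitution changes a factor by at most $\Lambda^C\cG$ in
$L^1$. All factors other than $\xi$ are bounded by $\Lambda^C$. First expand
$\xi=\chi(\xi)+\psi$, using $\|\psi\|_2^2\le\cG$ if $\psi$ occurs twice. Then make the
other substitutions one at a time. The total change at order $\eps^j$ is at most
$\eps^j\Lambda^{C(j+1)}\cG$, and the sum over $j\ge1$ is at most $\cG$. The same
argument applies to $\cR_A$.

{\bf Step 4.} We treat the order $\eps^0$. For $\cR_A$ the difference is
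\[
2\int\sigma\,A_s:\nabla y_0+\tfrac12\la\sigma,v_A(2\zeta+\sigma)\ra .
\]
By Lemma~\ref{lem:kernels}(c) and~\eqref{eq:G}, this is at most
$C\Lambda K\|\psi\|_1+C\|\psi\|_2^2\le C\Lambda\cG$.

In the loop terms of $\cR_Z$, the field $g$ is differentiated. Since $\Theta_0$ is
linear, no undifferentiated $\beta$ occurs. A term with a factor $\xi$ or $\chi(\xi)$
contains $\beta''$, and vanishes under the substitutions. Thus every difference has
a factor supported in $E_t$, and is bounded by
\[
\Lambda^C\big(K|E_t|+|E_t|^{1/2}\|\psi\|_2\big)\le\Lambda^C\cG/K',
\]
with $C$ independent of $K'$. We fix $K'$ so large that these terms total at most
$\cG$.

There remains $\cR_0$. At order $\eps^0$ it equals
\[
-\frac12\int_0^\infty t\,\Big(
\big\la\vartheta_tJ_td,\ \Theta_0\,\vartheta_t\beta'(J_t\eta)J_td\big\ra
+\big\la\vartheta_tJ_t\omega^2\eta,\ \Theta_0\,\vartheta_t\beta(J_t\eta)\big\ra\Big)dt .
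\]
Consider the three functions $J_t\eta$, $e^{\gamma t/4}\la t\ra J_td$ and
$e^{\gamma t/4}\la t\ra^2J_t\omega^2\eta$. Each is the sum of a function bounded by
$CK$ and a function of $L^2$ norm at most $C\|\psi\|_2$. By~\eqref{eq:Et}, its
restriction to $E_t$ has $L^2$ norm at most $C\|\psi\|_2$ and $L^1$ norm at most
$C\|\psi\|_2^2/K'$. Using both bounds in~\eqref{eq:s}, we see that removing the
cutoffs changes the bracket by at most
\[
C\la t\ra^{-2}e^{-\gamma t/4}\big(1+\Lambda K/K'\big)\|\psi\|_2^2 .
\]
We may assume $K'\ge\Lambda K$, so the change in $\cR_0$ is at most $C\Lambda\cG$.

Without cutoffs, $g=s(\omega+\gamma)^{-2}\eta$. Then~\eqref{eq:R0} is a quadratic
form in $(\chi(\xi),\psi)$. By Lemma~\ref{lem:kernels}(c) and~\eqref{eq:s}, its
multipliers have $W$ norm at most $C\Lambda$. Setting $\psi=0$ changes it by at most
$C\Lambda(K\|\psi\|_1+\|\psi\|_2^2)$. This proves~\eqref{eq:remove}.

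Now combine~\eqref{eq:split}, \eqref{eq:R}, \eqref{eq:M}, \eqref{eq:remove} and
Lemma~\ref{lem:pol}, and note that $|s_1\int\sigma|\le\cG$. For suitable $P_0,P_1$,
the left side of~\eqref{eq:stress} is at most $C\Lambda(Q^*Q+\cG)$.
Proposition~\ref{prop:lower} yields~\eqref{eq:stress}.

{\bf Step 5.} We identify $P_0$ and $P_1$. Take the ground state of $H$ with
$N/(\rho L^3)\to a'$, where $a'$ is near $a$. Deform it, together with the torus, by
$1+\theta A$. As a function of $\theta$, its energy has derivative $-\la\Sigma_A\ra$
at $0$. By~\eqref{eq:V}, the second derivative is $O(\rho L^3)$.
Proposition~\ref{prop:lower} bounds this energy below by
\[
\rho L^3\big(d_\theta\,e(a'/d_\theta)-C\gamma^{1/2}\big),\qquad
d_\theta=\det(1+\theta A).
\]
At $\theta=0$ this bound is attained up to $C\gamma^{1/2}\rho L^3$. Choosing
$\theta=\pm\gamma^{1/4}$, we find
\[
\la\Sigma_A\ra=\rho L^3\big(P(a')\tr A+O(\gamma^{1/4})\big).
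\]
In this state $\la[H,B]\ra=0$, and by~\eqref{eq:mu},
$\la\cH_a\ra\le C\rho L^3(|a'-a|^2+\gamma^{1/2})$. Hence~\eqref{eq:stress} gives
\[
|P(a')\tr A-P_0-P_1(a'-a)|\le C\gamma^{1/4}+C\Lambda|a'-a|^2 .
\]
The choices $a'=a$ and $a'=a+\gamma^{1/8}$ prove~\eqref{eq:P}. \qed

\section{The hydrodynamic limit}\label{sec:hydro}

In this section we localize the two operator inequalities and insert them into the
balance of the relative energy. The parameters $\rho$ and $\Lambda$ are fixed as
$L\to\infty$, so all the kernels above have microscopic range.

\subsection{Localization}

Let $u$ be a smooth vector field on $\TT_1$, and let $\varphi\ge0$ have a smooth
square root. A superscript $\varphi$ on $\cH_a$, $\Sigma_A$, $B$ or $N$ indicates three
changes. Each $p_j$ is replaced by $\pi_j$. The contribution of particle $j$,
including half of each of its pair terms, is weighted symmetrically by
$\varphi(X_j)$. The volume $L^3$ is replaced by $L^3\int\varphi$.

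\begin{lemma}\label{lem:local}
Fix constants $a$ and $A$ as in Proposition~\ref{prop:stress}. Up to errors bounded
by $o(1)(H+N+L^3)$, we have $\cH_a^\varphi\ge0$ and
\[
\pm\Big(\Sigma_A^\varphi+i\Big[H+\sum_jV(X_j),B^\varphi\Big]-P_1N^\varphi
-\rho L^3(P_0-aP_1)\int\varphi\Big)\le C\Lambda\,\cH_a^\varphi .
\]
The errors are uniform for $u$ and $V$ in bounded sets of smooth functions.
\end{lemma}

\begin{proof}
We first use $\sum_j\pi_j^2+\cV$ in the commutator. Repeat the proofs of
Proposition~\ref{prop:lower} and of~\eqref{eq:stress}, with $Q_j=i\pi_j+Y_j$ and with
the weight $\varphi(x/L)$. Derivatives of the weight, and commutators of components of
$\pi_j$, are $O(1/L)$. They give errors of the permitted size.

Every scalar term in those proofs is an integral against an integrable
translation-invariant kernel, as in~\eqref{eq:form}. All its factors are bounded,
except at most two, whose $L^2$ norms are $O(\|1+\bar n\|_2)$. The weight now sits at
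one of the integration points. By dominated convergence applied to the kernel, moving
the weight or its square root to another point costs $o(1)\int(1+\bar n^2)$. This is
permitted by~\eqref{eq:V}. Hence every use of Fubini's theorem, integration by parts,
Plancherel's identity and Young's inequality remains valid with the weight, with the
same constants. Likewise, $\sqrt\varphi$ commutes with the operators in Step 2 above up
to $o(1)$ in norm, uniformly in the configuration. So the symmetrized gradient of
$\varphi Z$ is $\sqrt\varphi M\sqrt\varphi+o(1)$.

The rest of the Hamiltonian is
$\sum_j\big(\frac12\{u(X_j),p_j\}-\frac14|u(X_j)|^2+V(X_j)\big)$. Apart from terms with
a factor $1/L$, its commutator with $B^\varphi$ involves only the vector field
\[
\sum_iu(X_i)\cdot\nabla_iZ_j=\sum_i\big(u(X_i)-u(X_j)\big)\cdot\nabla_iZ_j .
\]
Here we used the translation invariance of $Z$. Since $u$ also commutes with $\bN Z$
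up to $o(1)$, this field has Euclidean norm $o(\sqrt N)$. The resulting error is again
permitted.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:euler}(i)}

{\bf Step 1.} We compute the rate of change of $\cE_L$. Initially $\la H\ra=O(L^3)$.
This bound persists, because
$|\partial_\tau\la H\ra|\le2\|\nabla V\|_\infty\sqrt{N\la H\ra}$. The observables in
$\cE_L$ that depend on $a$ or $u$ are at most linear in the momenta. Their commutators
with the Hamiltonian are therefore given by Poisson brackets, up to ordering errors
that vanish as $L\to\infty$.

Let $\mathfrak f_j=-L\nabla_j\cV$, and evaluate all macroscopic functions at $X_j$.
Equations~\eqref{eq:euler} give the brackets
\begin{align*}
\partial_\tau\pi_j^2&=2\pi_j\cdot\mathfrak f_j+2\pi_j\cdot\nabla e'(a)
-2\pi_j\cdot Du\,\pi_j,\\
\partial_\tau\cV&=-2\sum_jp_j\cdot\mathfrak f_j,\\
\partial_\tau\big(e'(a(X_j,\tau))\big)&=2\pi_j\cdot\nabla e'(a)-P'(a)\dv u .
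\end{align*}
They also give $\partial_\tau\int P(a)=\int(P-aP')\dv u$. The force terms add up to
$-\sum_ju(X_j)\cdot\mathfrak f_j$. We symmetrize this sum over pairs and expand $u$ to
first order. By~\eqref{eq:V} the remainder is $O(L^2)$. Thus
\begin{equation}\label{eq:balance}
\partial_\tau\cE_L=-\frac1{\rho L^3}\Big\la\Sigma_{Du}-\sum_j(P'(a)\dv u)(X_j)\Big\ra
+\int(P-aP')\dv u+o(1).
\end{equation}
Here $\Sigma_{Du}$ is the stress with $\pi_j$ in place of $p_j$, and with $Du(X_j)$ in
place of $A$.

{\bf Step 2.} Put $D=\|Du\|_\infty$; the case $D=0$ of the bound on $\cE_L$ is immediate
from~\eqref{eq:balance}. Divide the time interval into short pieces, and take a fine
partition of unity $\{\varphi\}$ on $\TT_1$ with smooth square roots. On each piece and
each support, freeze $a$ and $A=Du/D$, and apply Lemma~\ref{lem:local}. The freezing
errors vanish if the partitions are refined after the limit $L\to\infty$.

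We have $\la B^\varphi\ra=O(L^3)$, and the explicit $\tau$-derivative of $B^\varphi$ is
also $O(L^3)$. Since $t=L\tau$, over each piece
\[
\int\Big\la i\Big[H+\sum_jV(X_j),B^\varphi\Big]\Big\ra\,d\tau=O(L^2).
\]
The corrector therefore drops out. By~\eqref{eq:mu}, the sum of the
$\la\cH_a^\varphi\ra/(\rho L^3)$ is $\cE_L+O(\gamma^{1/4})$, up to freezing errors. Let
$\cE=\limsup_L\cE_L$. From~\eqref{eq:P}, \eqref{eq:balance} and Fatou's lemma we obtain
\begin{equation}\label{eq:gronwall}
\cE(\tau_2)\le\cE(\tau_1)+C_2\Lambda D\int_{\tau_1}^{\tau_2}
\big(\cE(\tau)+C\gamma^{1/8}\big)d\tau ,
\end{equation}
where $C_2$ depends only on $v$ and $I$. The first assertion of Lemma~\ref{lem:local}
shows in the same way that
\begin{equation}\label{eq:positive}
\liminf_L\cE_L\ge-C\gamma^{1/4}.
\end{equation}
This last bound holds for arbitrary smooth profiles with density near $I$, whether or
not they solve~\eqref{eq:euler}.

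{\bf Step 3.} Inequality~\eqref{eq:gronwall} holds for every admissible $\Lambda$.
Suppose that $\cE(\tau_1)\le e^{-\Lambda/8}$. By Gronwall's lemma,
\[
\cE(\tau)\le Ce^{-\Lambda/16}\le e^{-(\Lambda/4)/8}\qquad
\text{for }0\le\tau-\tau_1\le(16C_2D)^{-1}.
\]
Start with $\Lambda=\Lambda_*$, and divide $\Lambda$ by $4$ after each such interval. At
most $1+16C_2c\log\rho$ intervals are needed. If $c$ is small, $\Lambda$ never falls
below $8\rho^\kappa$. Hence $\cE\le\exp(-\rho^\kappa)$ on $[0,\tau_*]$.

{\bf Step 4.} Fix $\tau$. Apply~\eqref{eq:positive} to the same states, with the profiles
$\widetilde u=u+4\theta g$ and $\widetilde a$, where $e'(\widetilde a)=e'(a)+\theta f$.
These exist for small $\theta$, since $e''\ge\vh(0)/2$. The new relative energy is
\[
\cE_L-\theta\bigg(\frac1{\rho L^3}\Big\la\sum_j\big(f(X_j)+2\{g(X_j),\pi_j\}\big)\Big\ra
-\int af\bigg)+O(\theta^2).
\]
Take $\theta=\pm\exp(-\rho^\kappa/2)$. Then the bracket is $O(\exp(-\rho^\kappa/2))$ in
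the limit. Since $\{g,p_j\}=\{g,\pi_j\}+g\cdot u$, the assertion on the density and the
current follows. \qed

\section{Conclusion}\label{sec:conclusion}

The pair kernel and its higher-order companions do more than describe stationary
states. They also give an inequality that ties the stress of an arbitrary state to its
excess energy. For a weakly coupled gas at zero temperature, this inequality yields
Euler's equations with the quantum pressure, with no ergodic hypothesis.

Several questions remain. The first is whether the exponentially small error vanishes at
fixed $\rho$. Our method is perturbative and cannot see vortex rings, whose energy is of
order $\rho$. A second is to admit vacuum, which would justify the frequency shifts
of~\cite{PS} in a harmonic trap. A third is the dilute gas of hard spheres, for which the
transformation must also resolve the two-body scattering at short distances.

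\end{document}
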